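# Counting sink-free orientations and read-twice CNF solutions deterministically in near-quadratic time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that approximates the number of sink-free orientations of any multigraph with $n$ vertices and $m$ edges, within a factor $1\pm\varepsilon$, in time $O(m+n^2\varepsilon^{-1}\log^5(2n/\varepsilon))$. The best previous deterministic algorithm required minimum degree at least 3 and took time $O(n^{33}\varepsilon^{-32}\log(n/\varepsilon))$. Our algorithm applies to every CNF formula in which each variable occurs at most twice, which answers a question of Lin, Liu and Lu. We also sample an exactly uniform sink-free orientation of any multigraph in expected linear time.

## 1. Introduction

An orientation of a multigraph is *sink-free* if every vertex has an outgoing edge. A loop has two orientations, both outgoing. A CNF formula is *read-twice* if every variable occurs at most twice.

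Sink-free orientations are the solutions of a read-twice formula with one clause per vertex and one variable per edge, each variable occurring once with each sign. If instead all occurrences are positive, the solutions are the edge covers. Throughout, $n$ counts clauses (vertices) and $m$ counts variables (edges).

### Previous results

Bubley and Dyer [BD] proved that counting sink-free orientations is #P-complete, and gave a randomised approximation scheme for all read-twice formulas. The best later results that we know of are as follows.

* **Deterministic counting, minimum degree at least 3.** Anand, Freifeld, Guo, Wang and Wang [AFGWW] gave a deterministic approximation scheme (FPTAS) for sink-free orientations of such graphs. Its running time is $O(n^{73}\varepsilon^{-72}\log(n/\varepsilon))$ in the preprint and $O(n^{33}\varepsilon^{-32}\log(n/\varepsilon))$ in the published version.
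* **Deterministic counting, monotone formulas.** Lin, Liu and Lu [LLL] gave an FPTAS for edge covers, with running time $O(n^2m(m/\varepsilon)^{\log_2 6})$.
* **Randomised counting.** For sink-free orientations the bounds are $O((n/\varepsilon)^2\log(n/\varepsilon))$ for minimum degree at least 3 [AFGWW], and $\widetilde O(n^3/\varepsilon^2)$ in general (via [GH]; see [AFGWW]).
* **Sampling.** Sink popping [CPP] gives an exact sample in expected time $O(n^2)$ [GH]. For minimum degree at least 3, [AFGWW] give an approximate sample in time $O(m\log(m/\varepsilon))$.

Two problems left open in [AFGWW] are to handle vertices of degree 2, and to give an FPTAS for all read-twice formulas. They attribute the second question to [LLL].

General results do not settle these problems. The algorithms for the independence polynomial in [PR, HSV] need bounded degree and constant slack in Shearer's condition to run in polynomial time, and the slack tends to zero already on long cycles. Yin and Zhang [YZ] recently removed the degree restriction for several spin systems, but they too assume constant slack.

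### New results

We use a word RAM with words of $O(\log((n+m)/\varepsilon))$ bits. Counts are output in floating point.

**Theorem 1.** There is a deterministic algorithm that, given a read-twice CNF formula with $n$ clauses, $m$ variables and $Z$ solutions, and given $0<\varepsilon<1$, outputs $\widetilde Z$ with $(1-\varepsilon)Z\le\widetilde Z\le(1+\varepsilon)Z$ in time
$$O\!\left(m+\frac{n^2}{\varepsilon}\log^5\frac{2n}{\varepsilon}\right).$$
In particular, this holds for the number of sink-free orientations of an arbitrary multigraph.

This gives an FPTAS in both open cases. Apart from logarithmic factors and the time to read the input, the bound also improves on the *randomised* bound for minimum degree 3 by a factor $1/\varepsilon$.

**Theorem 2.** Given any multigraph, one can output an exactly uniform sink-free orientation, or report that none exists, in expected time $O(n+m)$. Here a uniformly random word costs unit time.

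### Method

We use a signed version of the recursion of [LLL], in the style of Weitz [We]. This recursion has no uniform rate of contraction, so we do not truncate it at a fixed depth. Instead we give each node of a partial computation tree a computable weight. The weights bound the error at the root (Lemma 8). After rescaling they also form a flow of total value at most $1/2$ (Lemma 7). We expand only nodes of large weight, and the flow bound limits how often this can happen.

The weights are modelled on voltages in an electrical network. Comparisons between tree recursions and electrical networks go back to Lyons [Ly] and Pemantle and Peres [PP]. Non-uniform truncation, depending on degrees, was introduced by Li, Lu and Yin [LLY]. We add constraints one at a time as in [AFGWW], in an order adapted from Gonzalez's farthest-first traversal [Go].

Sections 2–6 give a self-contained proof of Theorem 1. Section 7 proves Theorem 2 using two known facts about sink popping.

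## 2. The recursion

A formula $\Phi$ comes with a set of variables, some of which may not occur in it. Let $Z(\Phi)$ be its number of solutions and $\mu_\Phi$ the uniform distribution on them. Write $\Phi-C$ for $\Phi$ with the clause $C$ deleted.

Call a read-twice formula *reduced* if every clause has at least two literals, all on distinct variables. In time $O(n+m)$ we delete tautologies, merge repeated literals and apply unit propagation, discarding the assigned variables. This either shows that $Z=0$ or gives a reduced formula with the same number of solutions. So we assume that the input is reduced and has at least one clause.

Every reduced formula is satisfiable. Indeed, any $t$ clauses contain at least $t$ distinct variables, so Hall's theorem gives each clause a variable of its own (cf. [To]).

A *state* is a pair $u=(\Phi,\ell)$, where $\Phi$ is reduced and $\ell$ is a literal whose variable occurs in at most one clause of $\Phi$. We call the state, and the literal,

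* *aligned* if $\ell$ occurs in $\Phi$;
* *opposed* if $\bar\ell$ occurs in $\Phi$;
* *free* otherwise.

Put $c_u=c(\Phi,\ell)=\mu_\Phi(\ell\text{ is true})$.

**Lemma 3.** Let $(\Phi,\ell)$ be a state. Set $\ell$ false and apply unit propagation. No empty clause arises, and the resulting formula $\Phi|_{\bar\ell}$ is reduced. Under $\mu_\Phi$ conditioned on $\ell$ being false, the unassigned variables have law $\mu_{\Phi|_{\bar\ell}}$. Propagation occurs only if $\ell$ is aligned.

*Proof.* The first assignment shortens at most one clause, and shortens none unless $\ell$ is aligned. Satisfying a unit clause deletes it and affects at most one other clause. Hence at all times there is at most one unit clause, and all other clauses have at least two literals. Unit propagation assigns only forced values, which gives the conditional law. ∎

For $x\in[0,1]^d$ define
$$f(x)=1-\prod_{i=1}^d(1-x_i),\qquad S(x)=\sum_{i=1}^d x_i .$$

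Let $u=(\Phi,\ell)$ be a state that is not free. Let $C$ be the clause containing the variable of $\ell$, and let $\ell_1,\dots,\ell_d$ be its other literals, where $d=d_u\ge1$. Put
$$r_u=\mu_{\Phi-C}(\ell_1\vee\dots\vee\ell_d).$$
The variable of $\ell$ does not occur in $\Phi-C$. So the solutions of $\Phi$ in which this variable satisfies $C$, and those in which it does not, are in the ratio $1:r_u$. Therefore
$$c_u=\frac{r_u}{1+r_u}\ \text{ if $u$ is opposed},\qquad c_u=\frac1{1+r_u}\ \text{ if $u$ is aligned}.\tag{1}$$
A free state has $c_u=1/2$. Thus $c_u\ge1/2$ unless $u$ is opposed.

Let $\Psi_1=\Phi-C$. Let $p_u$ be the number of the $\ell_i$ that are aligned in $\Psi_1$, and order the literals so that these come last. Define successively
$$v_i=(\Psi_i,\ell_i)\quad(i\le d),\qquad \Psi_{i+1}=\Psi_i|_{\bar\ell_i}\quad(i<d).$$

This construction can fail only if the propagation started by some $\ell_i$ assigns the variable of a later $\ell_j$. In that case $\ell_i$ is aligned in $\Psi_1$, and hence so is $\ell_j$. Thus $\bar\ell_j$ occurs nowhere, and the propagation sets $\ell_j$ true. It follows that $r_u=1$, and we call $u$ *forced*.

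If $u$ is neither free nor forced, we call $v_1,\dots,v_d$ its *children*. Lemma 3 and the chain rule give
$$r_u=f(c_{v_1},\dots,c_{v_d}).\tag{2}$$
Iterating defines the *computation tree* of a state. Each step deletes a clause, so a downward path has at most $n+1$ nodes.

## 3. Ordering the clauses

Let $\Gamma$ be the multigraph on the input clauses with one edge for each variable that occurs with both signs. Let $F$ consist of a spanning tree of each component of $\Gamma$. Write $K(C)$ for the component containing $C$. For a set $X$ of clauses put
$$\rho_X(C)=\min\{\operatorname{dist}_F(C,X),\,|K(C)|\},$$
where the distance is infinite if $K(C)$ does not meet $X$.

For $k=1,\dots,n$, let $C_k$ maximise $\rho_{\{C_1,\dots,C_{k-1}\}}$, and let $s_k\ge1$ be the maximum value. One breadth-first search of $F$ per step computes this order in total time $O(n^2)$.

**Lemma 4.** $s_k\le 2n/k$.

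*Proof.* The sequence $(s_k)$ is non-increasing. So $C_1,\dots,C_k$ are at pairwise $F$-distance at least $s_k$, and each lies in a component of size at least $s_k$. The balls of radius $\lceil s_k/2\rceil-1$ around them are disjoint, and each contains at least $s_k/2$ clauses. ∎

Let $\Phi_k=C_k\wedge\dots\wedge C_n$, on the full set of $m$ variables. Then
$$Z(\Phi_1)=2^m\prod_{k=1}^n r^{(k)},\qquad r^{(k)}=\mu_{\Phi_{k+1}}(C_k\text{ is satisfied}).\tag{3}$$

Fix $k$ until the end of Section 5, and put
$$s=s_k,\qquad W=2s+2.$$
Take a fresh variable $y$, and let $\Phi'_k$ be $\Phi_k$ with $C_k$ replaced by $C_k\vee\bar y$. The opposed state $o=(\Phi_k',y)$ has $r_o=r^{(k)}$. From now on, a *node* is a node of the computation tree of $o$.

**Lemma 5.**

(a) Every unit propagation used in defining this tree satisfies at most $s$ unit clauses.

(b) Every node $u$ has $c_u\ge 1/W$.

*Proof.* Let $X=\{C_1,\dots,C_{k-1}\}$. Call a clause $C\notin X$ *anchored* if $|K(C)|>s$. Since $\rho_X(C)\le s$, the *height* $\operatorname{dist}_F(C,X)$ of an anchored clause lies in $\{1,\dots,s\}$. Its *anchor* is the variable on the first edge of a fixed shortest $F$-path to $X$. That edge leads to a clause one step closer to $X$, so distinct clauses have distinct anchors.

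We claim that *an anchored clause contains its anchor for as long as the clause is present*. A clause $D'$ can lose a literal in two ways.

1. A literal $\ell_i$ of a deleted clause is set false, and $D'$ also contains $\ell_i$. This variable occurs twice with the same sign, so it is not an anchor.
2. A unit clause $D$ is satisfied, and $D'$ contains the opposite literal. This variable is an edge $DD'$ of $\Gamma$. If $D'$ is anchored, then so is $D$. By induction the variable is the anchor of $D$, so it is not the anchor of $D'$.

This proves the claim.

(a) The successive unit clauses form a path in $\Gamma$. Either this path lies in a component of size at most $s$, or it follows anchors and the height decreases at each step. In both cases it has at most $s$ clauses.

(b) Suppose $(\Phi,\ell)$ is opposed, with clause $D$, and let $\ell'$ be any other literal of $D$. By (1) and the definition of $r$,
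$$\frac1{c(\Phi,\ell)}\le 1+\frac1{c(\Phi-D,\ell')}.\tag{4}$$
Starting from $u$, apply (4) until the state is no longer opposed. The deleted clauses $D_1,\dots,D_t$ form a path in $\Gamma$, and $1/c_u\le t+2$. If these clauses are not anchored, then $t\le s$.

If they are anchored, leave each clause through its anchor unless it was entered through its anchor, in which case leave it through any other literal. Once a clause is left through its anchor, the next clause is not entered through its own anchor. So the path has two parts, each possibly empty. In the first, clauses are entered through their anchors and heights increase. In the second, clauses are left through their anchors and heights decrease. Each part has at most $s$ clauses, so $t\le2s$. ∎

## 4. The main inequality

For $x\in(0,1]^d$ define
$$\beta(x)=\frac{f(x)}{(1+f(x))\,S(x)}.$$

**Lemma 6.**

(a) $\beta(x)\le 1/(1+S(x))$.

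(b) $\beta$ is non-increasing in each coordinate.

(c) If $0<a_i\le b_i\le1$ and $b_i\le(1+h)a_i$ for all $i$, then
$$\frac1{1+f(b)}\left(\frac{f(b)}{f(a)}-1\right)\le\beta(b)\,h .$$

*Proof.* (a) Since $f\le S$, we have $f/(1+f)\le S/(1+S)$.

(b) Let $Q=\partial f/\partial x_i=\prod_{j\ne i}(1-x_j)$. Then
$$Q\Big(1+\sum_{j\ne i}x_j\Big)\le\prod_{j\ne i}(1-x_j^2)\le1,$$
so $QS\le 1-Q+Qx_i=f$. Hence $f/S$ is non-increasing in $x_i$. So is $1/(1+f)$.

(c) Put $A_i=\prod_{j<i}(1-x_j)$, $B_i=\prod_{j>i}(1-x_j)$ and $N(x)=\sum_i x_iA_iB_i$. Telescoping from either end gives $f=\sum_i x_iA_i=\sum_i x_iB_i$. Therefore
$$f^2-SN=\sum_{i<j}x_ix_j(A_i-A_j)(B_j-B_i)\ge0 .$$
For $0<t\le1$ it follows that
$$t\frac{d}{dt}\left(\frac1{f(tb)}-\frac1{S(tb)}\right)=-\frac{N(tb)}{f(tb)^2}+\frac1{S(tb)}\ge0 .$$
Compare $t=1/(1+h)$ with $t=1$. Since $a\ge b/(1+h)$ coordinatewise,
$$\frac1{f(a)}\le\frac1{f(b/(1+h))}\le\frac1{f(b)}+\frac h{S(b)} .$$
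Multiplying by $f(b)/(1+f(b))$ gives (c). ∎

## 5. Adaptive truncation

Fix $0<\eta<1$ and put
$$\delta=\frac{\eta}{3W},\qquad L=\lceil\ln(1/\delta)\rceil .$$
Let $\alpha_u=1/W$ if $u$ is opposed, and $\alpha_u=1/2$ otherwise. Then $c_u\ge\alpha_u\ge 1/W$ for every node.

For a node that is not free, put $\sigma_u=\max\{d_u/W,\ p_u/2\}$. If $u$ has children, the last $p_u$ of them are aligned or free. Hence
$$\sum_{v\text{ child of }u}\alpha_v\ge\sigma_u.\tag{5}$$

Call $u$ *settled* if it is free, or forced, or has $\sigma_u\ge L$. A settled node that is not free has $1-r_u\le e^{-L}\le\delta$, either because it is forced or by (2) and (5). So by (1),
$$|c_u-\tfrac12|\le\delta/2\quad\text{for every settled }u.\tag{6}$$

A *truncation* $T$ is a subtree rooted at $o$ in which each internal node is unsettled and has all its children. Each leaf is marked *open* or *closed*, and closed leaves must be settled. To *process* an open leaf, close it if it is settled, and otherwise attach all its children as open leaves.

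The estimate $\hat c_u$ given by $T$ equals $1/2$ at every leaf and is computed by (1) and (2) at internal nodes.

### 5.1 Weights and flow

Set $g_u=1/2$ at the leaves of $T$. At an internal node $u$, let $\mathbf g$ be the vector of the values $g_v$ at its children, and set
$$g_u=\max\left\{\alpha_u,\ \frac{f(\mathbf g)}{1+f(\mathbf g)}\right\},\qquad \beta_u=\beta(\mathbf g).$$
The *weight* and the *flow* of a node $u$ are
$$\omega(u)=\prod_{t\text{ a proper ancestor of }u}\beta_t,\qquad \varphi(u)=\omega(u)\,g_u .$$

**Lemma 7.**

(a) $\alpha_u\le g_u\le1/2$ at every node, and $\beta_u\le1/(1+\sigma_u)$ at every internal node.

(b) $\varphi(o)\le1/2$, and $\sum_{v\text{ child of }u}\varphi(v)\le\varphi(u)$ at every internal node.

(c) Processing a leaf does not decrease the weight of any existing node.

*Proof.* (a) The bounds on $g_u$ are immediate. The bound on $\beta_u$ follows from them, (5) and Lemma 6(a).

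(b) We have $\omega(o)=1$. The sum equals $\omega(u)\beta_uS(\mathbf g)=\omega(u)f(\mathbf g)/(1+f(\mathbf g))\le\varphi(u)$.

(c) The value of $g$ at the processed leaf was $1/2$, so it does not increase. The recursion for $g$ is monotone, so no value of $g$ increases. By Lemma 6(b), no $\beta_u$ decreases. ∎

**Lemma 8.** If every open leaf of $T$ has weight at most $3\delta$, then $(1+\eta)^{-1}\le\hat c_o/c_o\le1+\eta$.

*Proof.* Assign an interval $[a_u,b_u]$ to each node. An open leaf gets $[1/W,1]$ and a closed leaf gets $[\frac{1-\delta}2,\frac{1+\delta}2]$. At an internal node, let $\mathbf a,\mathbf b$ be the vectors of endpoints at its children, and put $r^-=f(\mathbf a)$ and $r^+=f(\mathbf b)$. Set
$$[a_u,b_u]=\begin{cases}\left[\frac{r^-}{1+r^-},\frac{r^+}{1+r^+}\right]&\text{if $u$ is opposed},\\[4pt] \left[\frac1{1+r^+},\frac1{1+r^-}\right]&\text{if $u$ is aligned}.\end{cases}$$
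By Lemma 5(b), (6) and induction, this interval lies in $(0,1]$ and contains both $c_u$ and $\hat c_u$.

We first check that $b_u\ge g_u$. This is clear at leaves. At an internal node we have $b_u\ge c_u\ge\alpha_u$. For both types of node we also have $b_u\ge r^+/(1+r^+)$, which by induction is at least $f(\mathbf g)/(1+f(\mathbf g))$.

Let $h_u=b_u/a_u-1$. At an internal node, direct calculation gives
$$h_u=\frac1{1+r^+}\Big(\frac{r^+}{r^-}-1\Big)\ \text{ if $u$ is opposed},\qquad h_u=\frac{r^-}{1+r^-}\Big(\frac{r^+}{r^-}-1\Big)\ \text{ if $u$ is aligned}.$$
Since $\frac{r^-}{1+r^-}\le\frac12\le\frac1{1+r^+}$, parts (c) and (b) of Lemma 6 give, in both cases,
$$h_u\le\beta(\mathbf b)\max_v h_v\le\beta_u\max_v h_v,$$
where $v$ ranges over the children of $u$. Therefore $h_o\le\max_z\omega(z)h_z$, where $z$ ranges over the leaves. An open leaf contributes at most $3\delta W=\eta$. A closed leaf has weight at most 1, so it contributes at most $2\delta/(1-\delta)\le\eta$. ∎

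### 5.2 Growing the tree

A *thread* of $T$ is a maximal downward path in which every node except the last has exactly one child. The threads partition the nodes of $T$, and we identify a thread by its top node. The last node of a thread is a leaf or has at least two children.

Start with $T$ consisting of the open leaf $o$, and perform rounds of the following kind.

> **Round.** Select an open leaf $z$ with $\omega(z)\ge\delta$. Let $i$ be the current number of nodes in its thread. Process the last node of this thread $i$ times in succession, stopping early if the processed node is closed or receives at least two children.

A round either doubles the length of the selected thread, or finishes that thread permanently with at most $2i$ nodes.

**Lemma 9.** Any sequence of rounds has length at most $(8/\delta)(1+\log_2(n+1))$.

*Proof.* By the doubling property, each thread is selected at most $1+\log_2(n+1)$ times. Consider $T$ after any number of rounds, and call a thread *used* if it has been selected. It suffices to show that at most $8/\delta$ threads are used.

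An unused thread is a single leaf, and the used threads form a rooted tree. Call a used thread *thin* if at most one used thread hangs directly from it. In a rooted tree, fewer than half of the vertices have two or more children. So it suffices to show that at most $4/\delta$ threads are thin.

Define the *loss* of a used thread to be the flow at its top, minus the total flow at the tops of the used threads hanging directly from it. By Lemma 7(b), losses are non-negative. Their sum telescopes to $\varphi(o)\le1/2$. We show that every thin thread $u_1,\dots,u_j$ has loss at least $\delta/8$.

*The loss is at least $\varphi(u_1)/2$.* This is clear if no used thread hangs from $u_j$. Otherwise let $v$ be the top of the only one. Then $v$ has a sibling $v'$ that is a leaf. They have equal weights and $g_{v'}=1/2\ge g_v$. Hence $\varphi(v)\le\varphi(u_j)/2\le\varphi(u_1)/2$.

*The flow $\varphi(u_1)$ is at least $\delta/4$.* If a node $u$ has a single child $v$, then
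$$\beta_u=\frac1{1+g_v},\qquad \frac1{g_u}\le1+\frac1{g_v}.\tag{7}$$
Consider the last time the thread was selected, and let $u_i$ be its last node at that time. Then $j\le2i$. At that time, (7) gave $g_{u_t}\ge1/(i-t+2)$ for $t\le i$, so
$$\delta\le\omega(u_i)\le\omega(u_1)\prod_{t=2}^i\frac{i-t+2}{i-t+3}=\frac{2\,\omega(u_1)}{i+1}.$$
By Lemma 7(c), the bound $\omega(u_1)\ge\delta(i+1)/2$ still holds in the present tree.

In the present tree, thinness implies that $u_j$ is a leaf or has a child that is a leaf. Hence $g_{u_j}\ge1/3$. By (7), $1/g_{u_1}\le j+2\le2(i+1)$. Thus $\varphi(u_1)\ge\delta/4$. ∎

### 5.3 Implementation

**Proposition 10.** Given $\Phi_k$ in the representation described below, one can deterministically compute $\tilde r$ with $|\ln(\tilde r/r^{(k)})|\le3\eta$ in time $O(W^2\eta^{-1}\log^3(2n/\eta))$.

*Proof.* **Stored values.** Each node of $T$ stores $g_u$, $\hat c_u$ and a number $M_u$. We set $M_u=1$ at open leaves, $M_u=0$ at closed leaves, and $M_u=\beta_u\max_vM_v$ at internal nodes, with a pointer to a maximising child. Then $M_o$ is the largest weight of an open leaf, and the pointers lead to such a leaf. While $M_o>2\delta$, we perform a round at that leaf.

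**Formulas.** We keep only one copy of the formula. Each clause is a doubly linked list with a size counter and a flag marking it as deleted. Each variable points to its occurrences. Deleting a clause, assigning a variable and finding the type of a literal each take constant time.

In a round we walk from $o$ to $z$, carrying out the deletions and assignments that define each successive state. We log these changes and undo them at the end of the round.

**Cost of a round.** By Lemma 5(a), passing from $u$ to one of its children costs $O(d_u+sp_u)=O(W\sigma_u)$. Updating the stored values at $u$ on the way back costs $O(d_u)$.

By Lemma 7(a), the proper ancestors $u$ of the selected leaf satisfy
$$\prod_u(1+\sigma_u)\le1/\omega(z)\le1/\delta .$$
They are unsettled, so $\sigma_u<L$, and hence $\sigma_u\le(1+L)\ln(1+\sigma_u)$. It follows that $\sum_u\sigma_u\le L(1+L)$, and the walk costs $O(WL^2)$.

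Processing a node that is free, or has $d_u=1$, takes constant time. The number of nodes processed in a round is at most the number of nodes on the walk. Only the last one can have $d_u\ge2$. If it has $d_u\ge WL$, we close it at once. Otherwise we read its clause, and close it if $p_u\ge2L$. In the remaining case we construct its children or discover that it is forced. All of this costs $O(WL)$.

So a round costs $O(WL^2)$. By Lemma 9, the total time is $O(\delta^{-1}WL^2\log(2n))$. Since $W\le 2n+2$, this is within the claimed bound.

**Precision.** Use fixed-point numbers with $B$ fractional bits. The maps defining $g_u$ and $\hat c_u$ are 1-Lipschitz in each argument on $[0,1]$. So the error at a node is $O(2^{-B})$ times the size of its subtree. Each $\beta_u$ is a quotient with denominator at least $1/W$, and each weight is a product of at most $n$ numbers in $[0,1]$. Thus all errors are at most $2^{-B}\operatorname{poly}(n,W,|T|)$.

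The time bound above makes $|T|$ polynomial in $n/\delta$ for as long as all selections have been valid. By induction over the rounds, $B=O(\log(n/\delta))$ therefore keeps all errors below $\delta/4$. With the threshold $2\delta$, every selected leaf has true weight at least $\delta$. At termination every open leaf has true weight at most $3\delta$, so Lemma 8 applies.

**Output.** Since $o$ is opposed, $c_o\le 1/2$ and $\hat c_o\le1/2$. Let $\tilde c$ be the computed value of $\hat c_o$, capped at $1/2$. As $\hat c_o\ge c_o/2\ge1/(2W)$, the relative rounding error is at most $\delta W/2=\eta/6$. Hence $|\ln(\tilde c/c_o)|\le3\eta/2$.

Output $\tilde r=\tilde c/(1-\tilde c)$. By (1), $r^{(k)}=c_o/(1-c_o)$. On $(0,1/2]$, the derivative of $\ln\frac c{1-c}$ with respect to $\ln c$ is $1/(1-c)\le2$. So $|\ln(\tilde r/r^{(k)})|\le3\eta$. ∎

## 6. Proof of Theorem 1

Reduce the formula and order its clauses as in Section 3, in time $O(m+n^2)$. Passing from $\Phi_k$ to $\Phi_{k+1}$ only requires setting one flag.

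Let $H_n=\sum_{k\le n}1/k$. For each $k$, apply Proposition 10 with
$$\eta_k=\frac{\varepsilon}{8kH_n}.$$
Substitute the estimates into (3). Their total logarithmic error is at most $\sum_k3\eta_k=3\varepsilon/8$. Evaluating the product with mantissas of $O(\log(2n/\varepsilon))$ bits adds at most $\varepsilon/8$. So $\widetilde Z/Z$ lies in $[e^{-\varepsilon/2},e^{\varepsilon/2}]\subseteq[1-\varepsilon,1+\varepsilon]$.

By Lemma 4, the value of $W$ at stage $k$ is $W_k=2s_k+2\le8n/k$. Therefore
$$\sum_{k=1}^n\frac{W_k^2}{\eta_k}\le\sum_{k=1}^n\frac{64n^2}{k^2}\cdot\frac{8kH_n}{\varepsilon}=\frac{512\,n^2H_n^2}{\varepsilon}.$$
Since $\log(2n/\eta_k)=O(\log(2n/\varepsilon))$, the total time is $O(m+n^2\varepsilon^{-1}\log^5(2n/\varepsilon))$. ∎

## 7. Exact sampling in linear time

Let $G=(V,E)$ be a multigraph. For $U\subseteq V$, let $\mu_U$ be the uniform distribution on orientations with no sink in $U$, assuming that one exists. To *pop* a sink is to re-orient all its edges independently and uniformly.

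Start from a uniform orientation and repeatedly pop a sink in $U$, chosen by any rule. We use two known facts [CPP, KS, GJL]. Both are proved, for all extremal instances of partial rejection sampling, in [Je, Section 2].

* **(F1)** The process terminates almost surely, and its output has law $\mu_U$.
* **(F2)** For $U=V$, the expected number of pops at $v$ is the number of orientations whose only sink is $v$, divided by the number of sink-free orientations. Equivalently, it is $1/r_v-1$, where $r_v=\mu_{V\setminus\{v\}}(v\text{ is not a sink})$.

We simulate the pops at vertices of degree 2 in batches, and show that the remaining pops have linear total cost.

### Preprocessing

The edge at a vertex of degree 1 must point away from it. Fix that edge, delete it together with the vertex, and repeat. If an isolated vertex is ever present, there is no sink-free orientation. Give each component that is a cycle one of its two cyclic orientations, uniformly at random.

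The remaining graph has minimum degree at least 2, so it has a sink-free orientation. Its edges split into *chains*: paths, possibly closed, whose ends have degree at least 3 and whose interior vertices have degree 2.

The *terminals* are the vertices of degree at least 3, together with one interior vertex from each closed chain of length at least 2. They cut the chains into *segments*. Each segment is a loop or has distinct ends. A vertex with a loop is never popped, so loops are oriented once and then ignored.

Consider a segment $w_0,\dots,w_q$ with no interior sink. For some $j\in\{0,\dots,q\}$, its first $j$ edges point towards $w_0$ and the others point away from $w_0$. Call $j$ its *position* as seen from $w_0$.

**Lemma 11.** Suppose the position is $j\ge1$. Re-orient the first edge uniformly, and then pop interior sinks, the one nearest $w_0$ first, until none remains. The new position is $j$ with probability $j/(j+1)$, and is each of $0,\dots,j-1$ with probability $1/(j(j+1))$.

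*Proof.* None of $w_j,\dots,w_q$ is popped, because those that are interior keep their outgoing edges. So the law $\kappa_j$ of the new position does not depend on $q\ge j$.

Take $q=j$, and start from a uniform position in $\{1,\dots,j\}$. After the first edge is re-oriented, the orientation of the path has law $\mu_{\{w_2,\dots,w_{j-1}\}}$. By (F1), this is also the law reached from a uniform orientation by popping only at $w_2,\dots,w_{j-1}$. Continuing to pop at all interior vertices therefore gives $\mu_{\{w_1,\dots,w_{j-1}\}}$, again by (F1). This is the uniform law $\nu_j$ on the positions $\{0,\dots,j\}$.

Hence $\kappa_1+\dots+\kappa_j=j\nu_j$ for every $j$. Subtracting gives $\kappa_j=j\nu_j-(j-1)\nu_{j-1}$, which is the stated law. ∎

### The sampler

Give each segment an independent uniform position. While some terminal $v$ is a sink, independently update the position, as seen from $v$, of each segment at $v$ using Lemma 11. Finally write out the orientation.

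This simulates sink popping with priority given to non-terminals, so by (F1) the output is uniform. We maintain the out-degrees of the terminals and a list of the sinks, so a pop at $v$ costs $O(\deg v)$ expected time. By (F2), Theorem 2 follows from the next lemma.

**Lemma 12.** $\sum_v\deg(v)/r_v\le11m$, where $v$ ranges over the terminals without loops.

*Proof.* Vertices with loops are never sinks, so we omit them from all sets $U$ below. For $u\notin U$ and an edge $e$ at $u$, let $c(U,u,e)$ be the $\mu_U$-probability that $e$ points away from $u$. For a loop, set this quantity to $1/2$.

Let $w$ be the other end of $e$. If $w\notin U$, then $c(U,u,e)=1/2$. Otherwise let $e_1,\dots,e_d$ be the other edges at $w$. Equations (1) and (2) become
$$\frac1{c(U,u,e)}=1+\frac1{f(c_1,\dots,c_d)},\qquad c_i=c(U_i,w,e_i),\tag{8}$$
where $U_i$ is $U$ with $w$ and the far ends of $e_1,\dots,e_{i-1}$ removed. By induction on $|U|$, all these probabilities are positive.

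For $d=1$, the right side of (8) is $1+1/c_1$. In general, $f\ge1-e^{-S}\ge S/(1+S)$, so by Cauchy–Schwarz,
$$\frac1{f(c_1,\dots,c_d)}\le1+\frac1{\sum_ic_i}\le1+\frac1{d^2}\sum_i\frac1{c_i}.\tag{9}$$

Each chain has two directions. For a directed chain $P$ with $|P|$ edges, first vertex $u$ and first edge $e$, put
$$R(P)=\max_{U\not\ni u}\frac1{c(U,u,e)}.$$
Let $w$ be the last vertex of $P$ and let $d=\deg w-1\ge2$. Apply (8) along $P$. If a vertex outside $U$ is met, the result is at most $|P|+1$. Otherwise apply (9) at $w$. In both cases,
$$R(P)\le|P|+1+\frac1{d^2}\sum_QR(Q),$$
where $Q$ ranges over the $d$ directed chains leaving $w$ other than the reverse of $P$.

Sum this over all $P$. A directed chain $Q$ leaving a vertex of degree $d+1$ appears on the right exactly $d$ times, with total coefficient $1/d\le1/2$. Also $\sum_P(|P|+1)\le4m$. Hence $\sum_PR(P)\le8m$.

If a terminal $v$ without loops has degree at least 3, then $1/r_v\le R(P)$ for each of the $\deg v$ directed chains $P$ leaving it. These terminals contribute at most $8m$.

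Every other terminal $v$ has degree 2 and lies on its own closed chain, of length $q\ge2$ say. Apply (8) around this cycle, listing the next cycle edge first and using $f\ge c_1$. This gives $1/r_v\le q+1$. These terminals contribute at most $\sum 2(q+1)\le3m$. ∎

This completes the proof of Theorem 2.
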